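# Lang's conjecture for grand orbits of polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all algebraic relations, in any number of variables, that hold for a Zariski dense set of tuples from a grand orbit of a non-exceptional polynomial over $\overline{\mathbb Q}$. This proves Schmidt's dynamical analogue of Lang's conjecture for one grand orbit. For arbitrary tuples of such polynomials and arbitrary starting points, we prove the conjecture for curves and for small orbits, and we reduce the general case to forward orbits. The main new tool is an almost optimal lower bound for Galois orbits, which replaces Kummer theory.

## 1. Introduction

Let $f$ be a polynomial of degree $d\ge2$, with iterates $f^m$. The forward, small and grand orbits of a point $\alpha$ are
$$\mathcal O_f(\alpha)=\{f^m(\alpha):m\ge 0\},\qquad \mathcal S_f(\alpha)=\bigcup_m f^{-m}(f^m(\alpha)),\qquad \mathcal G_f(\alpha)=\bigcup_{k,m}f^{-k}(f^m(\alpha)).$$

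Lang's conjecture describes the subvarieties of a semiabelian variety that contain a dense set of points from the division group of a finitely generated group. Its proof reduces to the finitely generated case by Kummer theory [La, H, McQ]. Schmidt [S, Conjecture 1] proposed a dynamical analogue in which grand orbits replace division groups. It combines the dynamical Manin–Mumford and Mordell–Lang problems.

Call $f$ *non-exceptional* if it is not affinely conjugate to $X^d$ or to $\pm$ a Chebyshev polynomial. Fix non-exceptional $f_1,\dots,f_n\in\overline{\mathbb Q}[X]$. Let $F=(f_1,\dots,f_n)$ act coordinatewise on $\mathbb A^n$ and on its coordinate projections.

An irreducible curve in the $(X_i,X_j)$-plane with both coordinates nonconstant is a *special curve* if it is preperiodic under $(f_i^a,f_j^b)$ for some $a,b\geq1$. A *special subvariety* of $\mathbb A^n$ is an irreducible component of a set defined by conditions of the forms "$X_i$ is a given constant" and "$(X_i,X_j)$ lies on a given special curve". It is a product of points and curves. In this setting, the conjecture takes the form that a variety with a Zariski dense set of points in $\prod\mathcal G_{f_i}(\alpha_i)$ is special.

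### Previous results

* Schmidt [S] treated plane curves, with one polynomial $f$ and one non-preperiodic point $\alpha$. He settled the small orbit. He settled the grand orbit when $\mathcal O_f(\alpha)$ is unbounded at a finite place of good reduction prime to $d$. This excludes, for example, all monic $f\in\mathbb Z[X]$ with $\alpha\in\mathbb Z$.
* Ghioca, Nguyen and Ye [GNY] treated points whose canonical heights tend to zero, in all dimensions.
* For forward orbits, Ghioca, Tucker and Zieve [GTZ] treated lines, and Xie [X1] treated plane curves when both coordinates are iterated equally often. See [Z1] for related rank-two results. The preprint [Z2] announces the equal-exponent case in all dimensions; we do not use it.
* Boxall, Jones and Schmidt [BJS] proved a lower bound of roughly $d^{m/4}$ for the degree of the splitting field of $f^m(X)-f^m(\alpha)$.

### New results

Write $\operatorname{Prep}(f)$ for the set of preperiodic points.

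**Theorem 1.** *Let $f_1,\dots,f_n\in\overline{\mathbb Q}[X]$ be non-exceptional and let $\alpha_1,\dots,\alpha_n\in\overline{\mathbb Q}$. Let $V\subset\mathbb A^n$ be irreducible, with a Zariski dense subset*
$$\Sigma\subset\prod_i\bigl(\mathcal G_{f_i}(\alpha_i)\cup\operatorname{Prep}(f_i)\bigr).$$

**(A)** *After permuting coordinates, $V=V_1\times V_2$, where $V_1$ is special and, for some $k$, the variety $F^k(V_2)$ has a Zariski dense set of points with all coordinates in the forward orbits $\mathcal O_{f_i}(\alpha_i)$. Either factor may be absent.*

**(B)** *The variety $V$ is special in each of the following cases:*

1. *all the pairs $(f_i,\alpha_i)$ are equal;*
2. *$V$ is a curve;*
3. *$\Sigma$ has bounded height, for example $\Sigma\subset\prod_i\mathcal S_{f_i}(\alpha_i)$;*
4. *the $f_i$ lie in $\mathbb Z[X]$ and have the same degree, and the $\alpha_i$ lie in $\mathbb Z$.*

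**Corollary.** *Let $f\in\overline{\mathbb Q}[X]$ be non-exceptional and let $\alpha\in\overline{\mathbb Q}$. An irreducible plane curve of degree $\delta$ that is not special, horizontal or vertical contains at most $B(f,\alpha,\delta)$ points of $\mathcal G_f(\alpha)^2$.*

The arithmetic input is the following bound. Here $K$ is a number field, $S$ is a finite set of places containing the archimedean ones, $O_S$ is the ring of $S$-integers, and $\hat h$ is the canonical height.

**Theorem 2.** *Let $f\in O_S[X]$ be monic and non-exceptional of degree $d$. For every $\varepsilon>0$ there are $\eta>0$ and $T_0$ with the following property. If $T\ge T_0$, $f^T(x)\in O_S$, $f^{T-1}(x)\notin K$ and $\hat h(x)\ge d^{-\eta T}$, then*
$$[K(x):K]\ge d^{(1-\varepsilon)T}.$$
*In particular, let $\alpha\in K$ be non-preperiodic. Every root of $f^m(X)=f^m(\alpha)$ that is not a root of $f^{m-1}(X)=f^{m-1}(\alpha)$ has degree $\gg_\varepsilon d^{(1-\varepsilon)m}$ over $K$.*

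The trivial upper bounds are $d^T$ and $d^m$.

We do not treat rational maps that are not polynomials, and our constants are ineffective. For non-exceptional polynomials, the part of the conjecture that remains open is the statement about forward orbits left by (A), outside the cases in (B).

### Method

We apply Runge's method to a curve carrying many Galois conjugates of one point (§5). The resulting height bound has an exponent independent of the number of conjugates, and this gives Theorem 2 (§6).

It also gives Galois conjugates of a point of $V$ whose orbits merge comparatively early, though not after a bounded number of steps. In §7 we pass to a variety of small degree through these conjugates. The cyclotomic Galois action at infinity on that variety produces points of $V$ whose orbits merge after a bounded number of steps. This forces the relations defining $V$ to be special (§§4, 8).

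The use of Böttcher coordinates and Fatou's theorem follows [S]. Lemma 3.1 and Proposition 4.2(b) are close to results of Saleh and Yap [SY]; we give direct proofs.

## 2. Conventions and quoted results

All polynomials that we iterate are non-exceptional. After conjugating and enlarging $K$ and $S$, we assume that they are monic with coefficients in $O_S$, that their degrees lie in $O_S^\times$, and that $\alpha_i\in O_S$. *Integral* means integral over $O_S$. The degrees of $f,g,f_i$ are $d,d',d_i$, and $h$ is the absolute logarithmic Weil height.

There is a Böttcher series $\Psi_f(w)=w+b_0+b_1w^{-1}+\cdots$ over $O_S$ with $f(\Psi_f(w))=\Psi_f(w^d)$. Let $\Phi_f$ be its compositional inverse. Both converge near $\infty$ at every place. The roots of $f^m(X)=f^m(\Psi_f(w))$ are the series $\Psi_f(\xi w)$ with $\xi^{d^m}=1$.

A plane curve is special if and only if its image under $(f^k,g^l)$ is special. Indeed, this map is finite and commutes with every $(f^a,g^b)$.

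**Sequences.** Fix a nonprincipal ultrafilter on $\mathbb N$. Limits of sequences are taken along it, and statements about sequences are meant for almost all indices. We suppress the index. A sequence in an irreducible variety $V$ is *generic* if it avoids each proper closed subset. Equivalently, it defines a generic point of $V$ in the ultrapower of $\overline{\mathbb Q}$. Every Zariski dense subset of $V(\overline{\mathbb Q})$ contains a generic sequence.

We use the following results.

**(Q1)** [GNY, Theorem 1.1; see also MSW] If an irreducible $V\subset\mathbb A^n$ has a generic sequence whose coordinates have canonical heights tending to $0$, then $V$ is special.

**(Q2)** [MS, Theorem 6.24] A curve periodic under $(g,g)$, with both coordinates nonconstant, is the graph or transposed graph of a polynomial commuting with an iterate of $g$. The linear polynomials commuting with an iterate of $g$ lie in the finite symmetry group of its Julia set.

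**(Q3)** [F, p. 250] If a nonempty relatively open subset of the Julia set of a polynomial is an analytic arc, then the polynomial is exceptional.

**(Q4)** An affine curve with infinitely many integral points over a number field has genus $0$ (Siegel). An affine curve with more than $2D^2$ points at infinity has only finitely many integral points of degree at most $D$ over a given number field [Le].

**(Q5)** [BV; BG, §2.9] Consider homogeneous linear equations in $k$ unknowns with algebraic coefficients, each equation of height at most $H$. Suppose their rational solutions form a subspace of codimension $\rho$ in $\mathbb Q^k$. Then this subspace has a basis of integer vectors $u_j$ with
$$\sum_j\log\|u_j\|_\infty\le\rho(H+\log k).$$
This form of the Bombieri–Vaaler theorem follows because the subspace is cut out by $\rho$ Galois conjugates of the equations.

**(Q6)** [X2, Theorem 1.13] Let $f_i\in\overline{\mathbb Q}[X]$ be non-exceptional of the same degree, with Böttcher coordinates $\Phi_i$. Let $a_i\in\overline{\mathbb Q}\subset\mathbb C$ have sufficiently large modulus. If a nonempty product $\prod\Phi_i(a_i)^{e_i}$ with nonzero integer exponents is a root of unity, then for some $i\ne j$ the $(f_i,f_j)$-orbit of $(a_i,a_j)$ is not Zariski dense. We use this only for Theorem 1(B)(4).

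## 3. Sibling curves

A *leaf curve* for $(f,g)$ is an irreducible complex plane curve containing a branch $(\Psi_f(t^a),\Psi_g(ct^b))$, with integers $a,b\ge1$ and $c\in\mathbb C^\times$. Its images under the maps $(f^k,g^l)$ are again leaf curves.

**Lemma 3.1.** *There are only finitely many leaf curves of degree at most $\delta$.*

*Proof.* We first show that $|c|=1$. Let $G_f,G_g$ be the Green functions. On the smooth projective model of the curve, with coordinates $x,y$, put $u=bG_f(x)$ and $u'=aG_g(y)$. Along the branch, $u'=u+\gamma$ with $\gamma=a\log|c|$. Suppose $\gamma\neq0$. By symmetry we may assume $\gamma>0$.

Let $\Omega$ be the component of $\{u>0\}$ containing the branch. At a finite point of $\Omega$ where $u'=u+\gamma$, both functions are positive, hence harmonic nearby. The identity therefore continues throughout $\Omega$. It follows that $u'=\gamma$ on $\partial\Omega$, so $\Omega$ is a component of $\{u'>\gamma\}$. Its boundary is then a compact semianalytic curve.

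Now $x(\Omega)$ is the basin of infinity of $f$, so $x(\partial\Omega)$ is the Julia set of $f$. This set is therefore an analytic curve away from finitely many points, contrary to (Q3).

For curves of degree at most $\delta$ we may take $a,b\le\delta$. Fix $a,b$. The identity $Q(\Psi_f(t^a),\Psi_g(ct^b))=0$ is a Zariski closed condition on $c\in\mathbb C^\times$ and on $Q$ in the projective space of polynomials of degree at most $\delta$. So the values of $c$ that occur form a Zariski closed subset of $\mathbb C^\times$. It lies in the unit circle, hence is finite. ∎

Call $x,x'$ *siblings* for $f$ if $f^m(x)=f^m(x')$ for some $m$. The least such $m$ is their *level*. A *sibling curve of level $m$* is the locus over $\overline K$ of a pair of transcendental siblings of level $m$. It is a leaf curve for $(f,f)$.

Let $L=\overline K(x_0,\dots,x_r)$, where the $x_i$ are transcendental siblings. The Böttcher expansions show that all the $x_i$ have the same poles and that these are simple. We call them *cusps*. Put
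$$\Delta(L)=[L:\overline K(x_0)]=\#\{\text{cusps}\},\qquad \chi(L)=2\operatorname{genus}(L)-2+\Delta(L).$$

**Lemma 3.2.** *There is an integer $s=s(f)\geq1$ with the following properties.*

(a) *A sibling curve of level $m$ has $\Delta\ge d^{m-2s}$. If $m\ge s$, it has $\chi\ge d^{m-2s}\Delta$. In particular, its genus is at least $2$ if $m>2s$.*

(b) *Call $m_1,\dots,m_r$ **separated** if $m_i\ge m_{i-1}+2s+2$ for all $i$, where $m_0=0$. If the levels $m_i$ of the pairs $(x_0,x_i)$ are separated, then*
$$\Delta(L)\ge\prod_{i=1}^r\tfrac12d^{m_i-2s},\qquad \chi(L)\le r\,d^{m_r}\Delta(L).$$

*Proof.* Put $\kappa=\chi/\Delta$. By Riemann–Hurwitz, $\kappa$ does not decrease when siblings are adjoined. Suppose that $L'$ is obtained by adjoining one sibling, of degree $e$ over $L$. The discriminant of its minimal polynomial has poles only at cusps, of order at most $e(e-1)$. Since the cusps are unramified, the total ramification of $L'/L$ is at most $e(e-1)\Delta(L)$. Hence
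$$\kappa(L')\le\kappa(L)+e-1.\tag{1}$$
Note that $\kappa(\overline K(x_0))=-1$.

By Lemma 3.1, choose $s$ so that every sibling curve of level $s$ has at least three cusps, and thus $\chi\ge1$. A sibling curve of level $m\ge s$ maps onto one of level $s$ by $(f^{m-s},f^{m-s})$. The target has at most $d^s$ cusps, so the map has degree at least $d^{m-2s}\Delta$. Riemann–Hurwitz gives $\kappa\ge d^{m-2s}$. Together with (1), this proves (a).

For (b), let $e_k\le d^{m_k}$ be the degree of $x_k$ over $\overline K(x_0,\dots,x_{k-1})$. By (a), monotonicity and (1),
$$d^{m_k-2s}\le\kappa(\overline K(x_0,\dots,x_k))\le e_1+\dots+e_k .$$
Separation gives $e_1+\dots+e_{k-1}\le2d^{m_{k-1}}\le\frac12d^{m_k-2s}$. Both claims follow. ∎

Since $f$ is not conjugate to $X^d$, the local degree of $f^2$ at a finite point is less than $d^2$. With $\theta=\sqrt{d^2-1}<d$, it follows that
$$\text{the local degree of $f^m$ at any finite point is at most } d\,\theta^m.\tag{2}$$

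**Lemma 3.3.** *Let $(\Omega,v)$ be an algebraically closed valued field containing $\overline K$, with $v$ trivial on $\overline K$. Let $x,x'$ be generic points in $\Omega$ of the same $K$-irreducible variety of degree at most $\delta$, with $x_i,x_i'$ siblings for $f_i$ for every $i$. Suppose that some coordinates of $x$ form a transcendence basis of $K(x)$ and have negative, $\mathbb Q$-linearly independent valuations.*

*If $x_l$ is transcendental and $v(x_l)\ge0$, then the level $m$ of $(x_l,x'_l)$ is at most $C\log(2\delta)$, where $C$ depends only on $f_l$.*

*Proof.* Write $f=f_l$, and let $b$ be the given basis. There is a nonzero relation $\sum_a p_a(x_l)b^a=0$ over $K$ of degree at most $\delta$. Among the monomials $b^a$ with $p_a\neq0$, a unique one, $b^{a_0}$, has least valuation.

Let $x''$ be a conjugate of $x'$ over $\overline K(x)$. Its coordinates are siblings of those of $x$. So its basis coordinates have the same valuations as $b$, and $v(x_l'')\ge0$. Applying the relation to $x''$ shows that the residue of $x_l''$ is a root of $p_{a_0}$. By (2), at most $d\theta^m$ roots of $f^m(X)-f^m(x_l)$ have a given residue. Thus $x_l'$ has degree at most $\delta d\theta^m$ over $\overline K(x)$.

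On the other hand, $\overline K(x)$ has degree at most $\delta$ over a purely transcendental extension of $\overline K(x_l)$. By Lemma 3.2(a), the degree of $x_l'$ over $\overline K(x)$ is at least $d^{m-2s}/\delta$. Comparing the two bounds proves the lemma. ∎

## 4. Criteria for being special

**Lemma 4.1.** *Let $W$ be an irreducible plane curve of degree at most $\delta$ with nonconstant coordinates $x,y$. If some map $(f^k,g^l)|_W$ has degree $e\ge C(f,g,\delta)$ onto its image, then $W$ is a leaf curve.*

*Proof.* A generic fibre has at least $e/\delta$ distinct first coordinates. So it contains two points whose first coordinates have large level. Lemma 3.3, with basis $\{y\}$, then shows that every pole of $y$ is a pole of $x$.

The poles of $y$ form a union of fibres, and there are at most $\delta$ of them. So at some pole of $y$ the map has ramification index at least $e/\delta$. At that pole, choose a local parameter $1/t$ with
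$$\Phi_f(x)=t^a,\qquad \Phi_g(y)=ct^bu,\qquad u=1+O(1/t),\qquad 1\le a,b\le\delta .$$
A positive power of $u$ is a constant times a monomial in $\Phi_f(f^k(x))$ and $\Phi_g(g^l(y))$. It is therefore a local function on the normalized image curve. Hence $u-1$ vanishes to order at least $e/\delta$. If $Q$ is an equation of $W$, then
$$Q(\Psi_f(t^a),\Psi_g(ct^b))=O(t^{\delta^2-e/\delta}).$$
The coefficients of this series are polynomials in $c^{\pm1}$ and the coefficients of $Q$. By Noetherianity, a bounded number of them generate the same ideal as all of them. So the series vanishes when $e$ is large. ∎

**Proposition 4.2.** *Let $V\subset\mathbb A^n$ be an irreducible hypersurface over $\overline K$ whose equation involves every variable. Let $z,z'$ be generic points of $V$ with $z_1,z_1'$ siblings of level $m$. Then $m$ is bounded in terms of $V$ and the $f_i$ in each of these cases:*

(a) *$n\ge3$, and $z_i'$ is algebraic over $\overline K(z_i)$ for all $i$;*

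(b) *$n=2$, the coordinates $z_2,z_2'$ are siblings, and $V$ is not special.*

*Proof.* Write $f=f_1$ and $g=f_2$.

(a) Let $Q$ be the equation of $V$, and put $R=\partial_1Q/\partial_2Q$. Write $dz_i'=u_i\,dz_i$ with $u_i\in\overline K(z_i,z_i')^\times$. Up to scaling, the only linear relation among the $dz_i$ is $\sum\partial_iQ(z)\,dz_i=0$. Therefore
$$u_1=u_2\,R(z)/R(z').$$

View $\overline K(z,z')$ as a function field in one variable over $\overline K(z_2,\dots,z_{n-1})$. Then $u_2$ and $z_2',\dots,z_{n-1}'$ are constants. There is a finite set $E\subset\overline K$, depending only on $V$, such that $R(z)$ is a unit at every place where $z_1$ takes a value in $\overline K\setminus E$. The same holds for $z'$.

Let $Z$ be the normalization of the sibling curve of $(z_1,z_1')$. Each point of $Z$ extends to a place of our function field. So at finite points of $Z$, the function $u_1$ can have a zero or pole only where $z_1\in E$ or $z_1'\in E$. There are at most $2|E|\Delta$ such points.

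Consider a finite point of $Z$ where $f^m$ has local degrees $a$ and $a'$ at the two coordinates. The ramification indices of $z_1$ and $z_1'$ there are $a'/\gcd(a,a')$ and $a/\gcd(a,a')$. If the first exceeds $1$, they differ, and $u_1$ has a zero or pole. By (2), the total ramification of $z_1$ on $Z$ is thus at most $2|E|\Delta\, d\theta^m$. But it equals $\chi+\Delta\ge d^{m-2s}\Delta$ for $m\geq s$. So $m$ is bounded.

(b) Suppose that $m$ can be arbitrarily large. Let $m'$ be the level of $(z_2,z_2')$, and put $\rho=[\overline K(z,z'):\overline K(z)]$. Lemma 3.2(a) gives $\rho\asymp d^m\asymp d'^{\,m'}$, with constants depending only on $V,f,g$.

All conjugates of $z'$ over $\overline K(z)$ lie in one fibre of $(f^m,g^{m'})|_V$. So this map has degree at least $\rho$, and its image has bounded degree. By Lemma 4.1, $V$ is a leaf curve, and hence so are these images. By Lemma 3.1, two images coincide, with exponents $m_1<m_2$ and $m_1'<m_2'$. That image is invariant under $(f^{m_2-m_1},g^{m_2'-m_1'})$, so $V$ is special. ∎

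The next proof begins by applying Siegel's theorem to preimages of a curve, as in [GTZ, X1].

**Proposition 4.3.** *Let $W$ be an irreducible plane curve with nonconstant coordinates. If $W$ contains infinitely many points of $\mathcal O_f(\alpha)\times\mathcal O_g(\beta)$, where $\alpha,\beta\in O_S$, then $W$ is special.*

*Proof.* Take a generic sequence $(f^a(\alpha),g^b(\beta))$ in $W$, so that $a,b\to\infty$. In the ultrapower put
$$x_k=f^{a-k}(\alpha),\qquad y_l=g^{b-l}(\beta),\qquad L_{k,l}=\overline K(x_k,y_l).$$
The locus of $(x_k,y_l)$ has infinitely many integral $K$-points. So every $L_{k,l}$ has genus $0$.

Fix $l$, and let $y'$ be a conjugate of $y_l$ over $L_{k,0}$. The extension $L_{k,l}/L_{k,0}$ has degree at most $d'^{\,l}$, hence at most $2d'^{\,l}$ branch points. Thus the genus of $L_{k,l}(y')$ is bounded independently of $k$. Its degree over $\overline K(y_l,y')$ tends to infinity with $k$. For large $k$, the latter field therefore has genus at most $1$, and $(y_l,y')$ has level at most $2s(g)$ by Lemma 3.2(a). Fix such a $k$. Then
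$$[L_{k,l}:\overline K(x_k)]\le C,$$
where $C$ is independent of $l$.

Let $m\le k$ be the largest level between $x_k$ and one of its conjugates over $L_{0,l}$. Then $x_{k-m}\in L_{0,l}$. Lemma 3.2(a) gives $[L_{k,l}:L_{0,l}]\ge d^{m-2s(f)}/C$. Since $[L_{k,l}:\overline K(x_{k-m})]\le Cd^m$, the degree of $L_{0,l}$ over $\overline K(x_{k-m})$ is bounded independently of $l$. So is its degree over $\overline K(y_l)$.

Put $k_l=k-m$. The locus $W_l$ of $(x_{k_l},y_l)$ thus has bounded degree. It maps onto $W$ under $(f^{k_l},g^l)$, with degree $\asymp d^{k_l}\asymp d'^{\,l}$. By Lemmas 4.1 and 3.1, we have $W_l=W_{l'}$ for some $l<l'$ with $k_l<k_{l'}$. Then $W_l$ is invariant under $(f^{k_{l'}-k_l},g^{l'-l})$, and $W$ is special. ∎

## 5. Runge's method for many siblings

For the classical method, see [BG, §9.6]. What matters below is that the exponent $5$ does not depend on $r$.

**Proposition 5.1.** *For each $r\geq1$ there is $C=C(f,K,S,r)$ with the following property. Let $x_0,\dots,x_r\in\overline K$ be integral siblings, and suppose that the levels $m_i$ of $(x_0,x_i)$ are separated. If $h(x_0)>Cd^{5m_r}$, then*
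$$[K(x_0,\dots,x_r):K]\ge C^{-1}d^{m_1+\dots+m_{r-1}}.$$

*Proof.* Put $M=d^{m_r}$, $\varphi=f^{m_r}$, $x=(x_0,\dots,x_r)$, $K'=K(\mu_M)$ and $E=K'(x)$. Absolute values extend the usual ones on $\mathbb Q$, and $n_v=[E_v:\mathbb Q_v]/[E:\mathbb Q]$. Implied constants depend only on $f,K,S,r$.

Call a place $v$ of $E$ *large* if $\log|x_0|_v\ge C_1M^4$. The constant $C_1$ is chosen in Step 4, and the implied constants before that choice do not depend on it. Large places lie over $S$. If there is no large place, then $h(x_0)\le|S|C_1M^4$. So we may assume that there is one.

*Step 1: the curve and its cusps.* Siblings have equal local canonical heights, so $\log^+|x_i|_v=\log^+|x_0|_v+O(1)$. At a large place we therefore have
$$x=\beta_\xi(w):=(\Psi_f(w),\Psi_f(\xi_1w),\dots,\Psi_f(\xi_rw)),$$
where $w=\Phi_f(x_0)\in E_v$ and $\xi\in\mu_M^r$. Moreover $\varphi'(x_i)\ne0$ for all $i$. So $x$ is a smooth point of the curve $\varphi(X_0)=\dots=\varphi(X_r)$, and lies on a unique component $Z$.

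At every large place, the formal branch $\beta_\xi$ is thus a cusp of $Z$. The curve $Z$ and all its cusps are defined over $K'$. The levels at its generic point are the $m_i$, since both are determined by $\xi$.

Let $B$ be the nonempty set of cusps arising from large places, and let $\Delta$ be the total number of cusps of $Z$. Then
$$|B|\le|S|\,M\,[K(x):K].$$
If $|B|>\Delta/2$, the required degree bound follows from Lemma 3.2(b). So assume $|B|\le\Delta/2$. We show that $h(x_0)=O(M^5)$.

*Step 2: interpolation in degree $O(M)$.* We claim that for any $(\lambda_\beta)\in (K')^B$ there is $P\in K'[X_0,\dots,X_r]$, of degree at most $4rM$, with
$$P(\beta(w))=\lambda_\beta w^{-1}+O(w^{-2})\qquad(\beta\in B).\tag{3}$$

The function $J=\prod_{i\geq1}\varphi'(X_i)$ has a pole of order $k=r(M-1)$ at every cusp. Put $L_0=2rM+k+2$. By Lemma 3.2(b),
$$L_0(\Delta-|B|)-(k+2)|B|\ge rM\Delta>2\operatorname{genus}(Z)-2.$$
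Riemann–Roch therefore gives a function $\psi\in K'(Z)$ on the normalization such that $\psi$ is regular away from the cusps, its poles have order at most $L_0$, and $J\psi$ has the expansions (3).

Now use Lagrange interpolation. For generic $a$, set
$$P(a,T_1,\dots,T_r)=\sum_{p\in Z,\ p_0=a}\psi(p)\prod_{i=1}^r\frac{\varphi(T_i)-\varphi(p_i)}{T_i-p_i}.$$
The coefficient of a monomial $T^\gamma$ is the trace to $K'(X_0)$ of a function with poles only at cusps, of order at most $L_0+k-|\gamma|$. It is therefore a polynomial in $a$ of at most that degree. So $\deg P\le L_0+k\le4rM$. Also $P|_Z=J\psi$, which proves the claim.

*Step 3: a small solution.* Consider polynomials of degree at most $4rM$. Write their coefficients as rational linear combinations of the elements $\omega\zeta$, where $\omega$ runs through an integral basis of $K$ and $\zeta\in\mu_M$. This gives $M^{O(1)}$ rational unknowns.

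Require that $P(\beta(w))=O(w^{-1})$ for all $\beta\in B$. These are $O(M|B|)$ equations over $K'$, so their rational solution space has codimension $O(M^2|B|)$. Each equation has height $O(M)$, by integrality of $\Psi_f$ outside $S$ and Cauchy's estimates at $S$. By (Q5), the solution space has a basis of integer vectors whose logarithmic norms sum to $O(M^3|B|)$.

By Step 2, the map $P\mapsto(\lambda_\beta)$ from this space onto $(K')^B$ is surjective. So at least $|B|$ basis vectors have nonzero image, and one of these has logarithmic norm $O(M^3)$.

We obtain a polynomial $P$ satisfying (3), with some $\lambda_\beta\neq0$. Its coefficients are algebraic integers all of whose conjugates have size at most $e^{O(M^3)}$.

*Step 4: the product formula.* At a large place with cusp $\beta$, Cauchy's estimates give
$$|\lambda_\beta|_v\le e^{O(M^3)},\qquad |P(x)-\lambda_\beta w^{-1}|_v\le e^{O(M^3)}|w|_v^{-2}.\tag{4}$$
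A nonzero $\lambda_\beta$ has height $O(M^3)$ and degree $O(M)$, so $|\lambda_\beta|_v\ge e^{-O(M^4)}$. Since $|w|_v\asymp|x_0|_v$, we can fix $C_1$ so large that (4) forces $P(x)\ne0$.

At large places, (4) gives $\log|P(x)|_v\le O(M^3)-\log|x_0|_v$. At the other places over $S$, we have $\log|P(x)|_v\le O(M^5)$. Outside $S$, we have $\log|P(x)|_v\le0$. The product formula yields
$$\sum_{v\text{ large}}n_v\log|x_0|_v=O(M^5).$$
The remaining places contribute $O(M^4)$ to $h(x_0)$. ∎

## 6. Galois orbits

**Lemma 6.1.** *For each $D$ there are $s_1$ and $C$ with the following property. If $x,x'$ are integral siblings of level $m\ge s_1$ and $[K(x,x'):K]\le D$, then $d^m\hat h(x)\le C$.*

*Proof.* By Lemma 3.2(a), choose $s_1$ so that every sibling curve of level $s_1$ has more than $2D^2$ cusps. The point $(f^{m-s_1}(x),f^{m-s_1}(x'))$ lies on one of these finitely many curves. By (Q4) it belongs to a finite set, so its height is bounded. ∎

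Let
$$\Gamma_i=\operatorname{Prep}(f_i)\cup\bigcup_k f_i^{-k}(O_S).$$
All elements of $\Gamma_i$ are integral. For a tuple $x=(x_i)_{i\in I}$ of non-preperiodic points $x_i\in\Gamma_i$, put $K_j=K(F^j(x))$. Let $T$ be the least index with $K_T=K$.

Call $j\ge1$ a *jump* if $K_{j-1}\ne K_j$. A jump has *type $i$* if $f_i^{j-1}(x_i)\notin K_j$. Every jump has at least one type, and $[K_{j-1}:K_j]\le\prod_i d_i$.

**Proposition 6.2.** *Consider a sequence of such tuples and a sequence $\Lambda\to\infty$ with*
$$\log[K(x):K]=O(\Lambda),\qquad \hat h(x_i)\ge e^{-o(\Lambda)}\quad(i\in I).$$
*Fix $\varepsilon>0$ and an integer $R\geq1$, and put $b=\lceil\varepsilon\Lambda\rceil$. Then every block $(\ell,\ell+b]$ with $\ell\equiv T\pmod b$ and $16b\le\ell\le T-b$ contains at least $R$ jumps.*

*Proof.* Fix $r$. Suppose that $\ell\ge16b$, and that $\ell+m_1,\dots,\ell+m_r$ are jumps of type $i$, with the $m_k$ separated and at most $3b$. Put $u_0=f_i^\ell(x_i)$. For each $k$, the point $u_0$ has a conjugate $u_k$ over $K_{\ell+m_k}$ that is a sibling of level exactly $m_k$. The degree of $u_k$ over $K_\ell$ is at most $[K_\ell:K_{\ell+m_k}]$. Also
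$$h(u_0)\ge d_i^{16b}e^{-o(\Lambda)}-O(1)>Cd_i^{15b}.$$
Proposition 5.1 therefore gives
$$[K_0:K]\prod_{k=1}^r[K_\ell:K_{\ell+m_k}]\ \gg_r\ d_i^{m_1+\dots+m_{r-1}},\tag{5}$$
uniformly in $\ell$.

Choose $r$ so that $2^{(r-1)b}/[K_0:K]\to\infty$. Enlarge $R$ so that any $R$ jumps include $r$ of one type with the spacing required for separation. We use descending induction on the blocks.

Suppose the top block $(T-b,T]$ has fewer than $R$ jumps. Then $K_{T-b}$ has bounded degree. Since $T$ is a jump, some $f_i^{T-b}(x_i)$ has a conjugate that is a sibling of level $b$. Its height tends to infinity, contrary to Lemma 6.1.

Next suppose that $(\ell+b,\ell+2b]$ has at least $R$ jumps and $(\ell,\ell+b]$ has fewer than $R$. Apply (5) to $r$ suitable jumps among the first $R$ of the upper block. Fewer than $2R$ jumps lie in each interval $(\ell,\ell+m_k]$, so the left side of (5) is $O([K_0:K])$. The right side is at least $2^{(r-1)b}$. This is a contradiction. ∎

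**Proof of Theorem 2.** Consider any sequence of points with $f^T(x)\in O_S$ and $f^{T-1}(x)\notin K$, where $T\to\infty$ and $\hat h(x)\ge d^{-o(T)}$. It suffices to show that $[K(x):K]\ge d^{(1-23\varepsilon)T}$ for every small fixed $\varepsilon>0$.

Apply Proposition 6.2 with $\Lambda=T$, and fix $r\ge\varepsilon^{-2}$. If $16b\le\ell\le T-3b$, then $(\ell+b,\ell+3b]$ contains a block. It therefore contains $r$ jumps $\ell+m_k$ with the $m_k$ separated. By (5) and the bound $[K_0:K]\le d^T$, one of them satisfies
$$[K_\ell:K_{\ell+m_k}]\ge d^{m_k-3T/r}.$$
Start at $\ell=16b$, and repeat this step until $\ell>T-3b$. There are at most $1/\varepsilon$ steps. Multiplying the degrees gives
$$[K_0:K]\ge d^{T-19b-3T/(r\varepsilon)}\ge d^{(1-23\varepsilon)T}.$$

For the last assertion, enlarge $S$ so that $\alpha\in O_S$, and let $x$ be a sibling of $\alpha$ of large level $m$. Then $\hat h(x)=\hat h(\alpha)>0$. Lemma 6.1 with $D=1$ gives $f^{m-s_1}(x)\notin K$. So $T>m-s_1$, and the first assertion applies. ∎

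## 7. Producing siblings of bounded level

### Hulls and models

Fix a sequence $N\to\infty$. Call a sequence of positive numbers *moderate* if it is at most $N^{o(1)}$. In this section, varieties and polynomials may vary with the index, but the number of variables is fixed. The degree of a $K$-irreducible variety is the sum of the degrees of its geometric components.

Given a sequence $z$ in $\overline K^n$, choose $K$-irreducible varieties $U\ni z$ of moderate degree and least possible dimension. By Bézout's theorem, every polynomial over $K$ of moderate degree that vanishes at $z$ vanishes on $U$. A variety of degree $\delta$ is cut out by polynomials of degree at most $\delta$, so this property determines $U$.

We call $U$ the *hull* of $z$. A generic point $\mathbf z$ of $U$ over $K$ is a *model* of $z$. Models have the following properties.

**(H1)** A polynomial over $K$ of moderate degree vanishes at $z$ if and only if it vanishes at $\mathbf z$.

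**(H2)** A subtuple of a model is a model of the corresponding subtuple. Galois conjugates over $K$ have the same hull.

**(H3)** Suppose that each entry of a tuple $\mathbf w$ is a root of a nonzero polynomial $P(\mathbf z,W)$, with $P$ over $K$ of moderate total degree. Then $(\mathbf z,\mathbf w)$ is a model of $(z,w)$ for some algebraic tuple $w$.

The first two are immediate from the characterization of the hull. For (H3), let $p(\mathbf z)$ be the product of the leading coefficients. By (H1), $p(z)\ne0$. So the specialization $\mathbf z\mapsto z$ extends to the integral extension $K[\mathbf z,1/p(\mathbf z),\mathbf w]$ of $K[\mathbf z,1/p(\mathbf z)]$, and this defines $w$. The locus of $(\mathbf z,\mathbf w)$ contains $(z,w)$, has moderate degree by Bézout, and has the same dimension as $U$. By (H2), it is the hull of $(z,w)$.

In the next lemma, each coordinate has a fixed polynomial attached to it, which defines its canonical height.

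**Lemma 7.1.** *Suppose that $(u,w)$ and $(u,w')$ in $\overline K^k\times\overline K$, with $k\ge1$, have the same hull. Suppose that this hull is a hypersurface $P(U,W)=0$ with $P$ involving $W$. If all coordinates of $(u,w)$ have canonical height at most $N^{-c}$, with $c>0$ fixed, then $\hat h(w')\to0$.*

*Proof.* Let $\delta\to\infty$ be a moderate integer bound for $\deg P$, and put $e=\deg_WP$. Let $g$ be the polynomial attached to the last coordinate. Choose $j$ with $A=\deg g^j\asymp\delta^3$, and put $L=4k\delta^2A$. These numbers are moderate.

We use the dynamical bases of [BR]. For a polynomial $f$ of degree $d$ and an integer $a=\sum a_id^i$ written in base $d$, the product $\prod_i(f^i(X))^{a_i}$ is monic of degree $a$. The vector of values at $t$ of these products, for $a<L$, has height $O(L\hat h(t)+\log L)$. Multiplying over the $k$ coordinates gives a basis of the polynomials in $U$ with all partial degrees less than $L$. Its vector of values at $u$ has height $O(\log L)$.

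We seek such polynomials $Q,Q_0,\dots,Q_{e-1}$ over $K$ with
$$Q(u)\,g^j(w)=\sum_{i<e}Q_i(u)w^i.\tag{6}$$
Using the basis above and an integral basis of $K$, this is one equation of height $O(\delta)$ in $[K:\mathbb Q](e+1)L^k$ rational unknowns.

Let $p(U)$ be the leading coefficient of $P$ in $W$. The hull of $u$ is $\mathbb A^k$, so $p(u)\ne0$. Multiply the terms of (6) by $p(u)^A$ and reduce using $P(u,w)=0$. They then lie in the $K$-span of the monomials $u^aw^i$ with $i<e$ and all $a_l<L+\delta A$. So the rational solution space has codimension at most
$$[K:\mathbb Q]\,e\,(L+\delta A)^k\le[K:\mathbb Q]\,(e+\tfrac12)L^k.$$
By (Q5), there is a nonzero integer solution of logarithmic norm $O(\delta^2)$.

By (H1), the relation (6) holds on the hull, hence at $(u,w')$. We have $Q\ne0$, because $P$ cannot divide a nonzero polynomial of smaller degree in $W$. By (H1) again, $Q(u)\neq0$. Taking heights in (6) at $(u,w')$ gives
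$$A\,\hat h(w')\le\delta\,\hat h(w')+O(\delta^2).$$
Thus $\hat h(w')=O(1/\delta)$. ∎

**Proposition 7.2.** *Let $z=(x,y)$ be a sequence with $x\in\prod_{i\in I}\Gamma_i$ and $y\in\overline K^J$, where $J$ may be empty. Suppose that*
$$N=[K(x):K]\to\infty,\qquad \hat h(x_i)\ge N^{-o(1)},\qquad \hat h(y_j)\le N^{-c}$$
*for all $i\in I$ and $j\in J$, with $c>0$ fixed. Then for every fixed $q$ there are sequences $z^{[k]}=(x^{[k]},y^{[k]})$, for $1\le k\le q$, such that:*

* *each $z^{[k]}$ has the same hull as $z$;*
* *the $x^{[k]}$ are distinct and have the same image under $F^q$;*
* *all coordinates of the $y^{[k]}$ have canonical heights tending to $0$.*

*Proof.* *Step 1: Galois conjugates.* We choose conjugates $z^{(0)}=z,z^{(1)},\dots,z^{(|I|+1)}$ inductively. Given $z^{(<r)}=(z^{(0)},\dots,z^{(r-1)})$, let $\delta_r\to\infty$ be a moderate upper bound for the degree of its hull and for all the numbers $1/\hat h(x_i)$.

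Apply Proposition 6.2 to $x$ with $\Lambda=\log N$, noting that $T\gg\log N$. For every small fixed $\varepsilon$, there is a jump between $\varepsilon\log N$ and $19\varepsilon\log N$. Letting $\varepsilon$ tend to $0$ slowly enough, we obtain jumps $m_r$ with
$$m_r=o(\log N),\qquad m_r/\log\delta_r\to\infty.$$
Put $z^{(r)}=\sigma z$, where $\sigma$ fixes $K_{m_r}$ but not $K_{m_r-1}$. Each $x_i^{(r)}$ is a sibling of $x_i$ of level at most $m_r$, with equality for some $i$.

*Step 2: a transcendence basis.* Take a model $(\mathbf z^{(0)},\dots,\mathbf z^{(|I|+1)})$ of the whole tuple, and write $\mathbf x=\mathbf x^{(0)}$. By (H1), the $\mathbf x_i^{(r)}$ are siblings of $\mathbf x_i$, with the same levels as before. In particular they are algebraic over $K(\mathbf x)$.

The transcendence degree of $\mathbf x$ over $K(\mathbf y^{(0)},\dots,\mathbf y^{(r)})$ is nonincreasing in $r$ and at most $|I|$. Fix $r\geq1$ at which it does not drop, and write $m=m_r$ and $\delta=\delta_r$. Then $\mathbf y^{(r)}$ has the same transcendence degree over $K(\mathbf y^{(<r)})$ as over $K(\mathbf z^{(<r)})$.

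Choose a transcendence basis of $K(\mathbf z^{(0)},\dots,\mathbf z^{(r)})$ among the coordinates as follows. Start with a basis for $\mathbf x$, extend it to a basis for $\mathbf z^{(<r)}$, and finally add a subtuple $\mathbf e$ of $\mathbf y^{(r)}$.

Let $\mathbf u$ consist of $\mathbf e$ together with a transcendence basis chosen among the coordinates of $\mathbf y^{(<r)}$. By the choice of $r$, the tuple $\mathbf u$ is a transcendence basis of $K(\mathbf y^{(0)},\dots,\mathbf y^{(r)})$.

*Step 3: the Galois action at infinity.* Embed $K(\mathbf z^{(0)},\dots,\mathbf z^{(r)})$ over $K$ in the algebraically closed Hahn series field $\overline K((t^{\mathbb R}))$. Do so by sending the chosen basis to monomials with negative, $\mathbb Q$-linearly independent exponents. The group $\operatorname{Gal}(\overline K/K)$ acts on coefficients and fixes this basis. Put
$$I_\infty=\{i\in I:v(\mathbf x_i)<0\}.$$

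For $i\notin I_\infty$, the degree of $\mathbf x_i^{(r)}$ over $K(\mathbf x)$ is at most $\delta^{O(1)}$. If $\mathbf x_i$ is transcendental, this follows from Lemma 3.3. Otherwise, $\mathbf x_i^{(r)}$ has degree at most $\delta$ over $K$.

An index $i$ at which the level equals $m$ lies in $I_\infty$. Indeed, $f_i^{m-1}(x_i)\notin K$ and $\hat h(x_i)\ge1/\delta=e^{-o(m)}$. So Theorem 2 gives $[K(x_i):K]\ge2^{m/2}>\delta$. Thus $\mathbf x_i$ is transcendental, and Lemma 3.3 excludes $v(\mathbf x_i)\ge0$.

Let $H\subset\operatorname{Gal}(\overline K/K)$ be the subgroup fixing $\mathbf z^{(<r)}$ and all $\mathbf x_i^{(r)}$ with $i\notin I_\infty$. It has index at most $\delta^{O(1)}$, and it fixes $\mathbf u$. For $i\in I_\infty$ there is a root of unity $\xi_i$, of order dividing $d_i^m$, such that
$$\tau\mathbf x_i^{(r)}=\Psi_{f_i}\bigl(\tau(\xi_i)\,\Phi_{f_i}(\mathbf x_i)\bigr)\qquad(\tau\in H).$$
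Let $M$ be the order of $\xi=(\xi_i)_{i\in I_\infty}$. One of the levels equals $m$, so $p^m\mid M$ for some prime $p$.

The classes congruent to $1$ modulo $M/p^{m-2}$ form a cyclic subgroup of $(\mathbb Z/M)^\times$ of order $p^{m-2}$. The image of $H$ in $(\mathbb Z/M)^\times$ has index at most $\delta^{O(1)}=p^{o(m)}$. It therefore contains the subgroup of order $p^q$ of this cyclic group. So there are $\tau_1,\dots,\tau_q\in H$ with
$$\tau_k\xi=\xi^{1+kM/p^q}.$$
The tuples $\tau_k\mathbf x^{(r)}$ are distinct. The order of $\xi_i^{M/p^q}$ divides both $p^q$ and a power of $d_i$, hence divides $d_i^q$. So these tuples have the same image under $F^q$.

*Step 4: specialization.* Each coordinate of $\tau_k\mathbf z^{(r)}$ satisfies the same equation of moderate degree over the chosen basis as the corresponding coordinate of $\mathbf z^{(r)}$. By (H3), there are points $z^{[k]}$ such that
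$$(\mathbf z^{(0)},\dots,\mathbf z^{(r)},\tau_1\mathbf z^{(r)},\dots,\tau_q\mathbf z^{(r)})$$
is a model of $(z^{(0)},\dots,z^{(r)},z^{[1]},\dots,z^{[q]})$. The first two assertions follow from (H1) and (H2).

Since $\tau_k$ fixes $\mathbf u$, the tuples $(u,y_j^{(r)})$ and $(u,y_j^{[k]})$ have the same hull. If $u$ is empty, they are Galois conjugate. Otherwise Lemma 7.1 applies. In both cases $\hat h(y_j^{[k]})\to0$. ∎

## 8. Points of unbounded degree

The following theorem applies to the grand orbits of all $S$-integers at once.

**Theorem 3.** *Let $n\geq2$, and let $V\subset\mathbb A^n$ be a geometrically irreducible hypersurface over $K$ whose equation involves every variable. Suppose that $V$ has a generic sequence $z\in\prod\Gamma_i$ with $[K(z):K]\to\infty$. Then $n=2$ and $V$ is a special curve.*

*Proof.* Every proper subset of the coordinates is algebraically independent on $V$. Let $I$ be the set of $i$ for which $\hat h(z_i)$ does not tend to $0$. Let $J$ be its complement, and write $z=(x,y)$ accordingly. If $I$ is empty, the theorem follows from (Q1). So assume that $I$ is nonempty.

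*Step 1: separating the heights.* We claim that $N=[K(x):K]\to\infty$. Otherwise $J$ is nonempty. Substitute $x$ into the equation of $V$ and take the norm to $\mathbb Q$. This gives a nonzero rational polynomial of bounded degree vanishing at $y$. Since $y$ has bounded height, (Q5) gives such a polynomial with bounded integer coefficients. This contradicts the genericity of $y$ in $\mathbb A^J$.

If some $j\in J$ has $\hat h(z_j)\ge N^{-o(1)}$, move it to $I$ and update $N$, which can only increase. After finitely many such moves, the hypotheses of Proposition 7.2 hold.

For arbitrarily large fixed $q$, we obtain points $z^{[1]},\dots,z^{[q]}$. By (H1), each is a generic sequence in $V$. From now on we regard them as generic points of $V$ in the ultrapower. We will pass to subfamilies whose size still tends to infinity with $q$.

*Step 2: matching the small coordinates.* We claim that, on a subfamily, the elements $y_j^{[k]}$ are mutually algebraic for each fixed $j\in J$.

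By (Q1), the locus of $(y^{[1]},\dots,y^{[q]})$ is special, hence a product of points and curves. Group its coordinates into classes of mutually algebraic elements. Representatives of distinct classes are then algebraically independent.

Each $y^{[k]}$ determines a set $A_k$ of $|J|$ classes. By the sunflower lemma, pass to a subfamily, of size $q'$, in which all pairwise intersections of the $A_k$ equal one set $A$. We may also assume that each class in $A$ occurs at the same coordinate index in every $y^{[k]}$.

Let $a$ be a tuple of representatives for $A$, and put $e=|J|-|A|$. The $y^{[k]}$ together have transcendence degree $q'e$ over $\overline K(a)$. Suppose $e\ge1$. Then $(x^{[k]},a)$ is algebraically independent, so $y^{[k]}$ has transcendence degree $e-1$ over $\overline K(x^{[k]},a)$. The algebraic closure of this field does not depend on $k$. Hence
$$q'e\le|I|+q'(e-1),$$
which is false for $q'>|I|$. So $e=0$, proving the claim.

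*Step 3: conclusion.* The $x^{[k]}$ are distinct tuples of siblings. At most $(\prod_i d_i)^m$ tuples have all levels at most $m$ relative to a given one. So, as $q$ grows, arbitrarily large levels occur in some coordinate. Proposition 4.2(a) gives $n=2$. If $J$ is empty, Proposition 4.2(b) finishes the proof.

It remains to treat $I=\{1\}$ and $J=\{2\}$. Write $g=f_2$. In the field $\overline K(z^{[1]},z^{[k]})$, the functions $x^{[1]}$ and $x^{[k]}$ have equal degrees, because they are siblings. Both points are generic on $V$, so $y^{[1]}$ and $y^{[k]}$ also have equal degrees.

By (Q1), the locus of $(y^{[1]},y^{[k]})$ is preperiodic under some $(g^a,g^b)$, and comparing degrees gives $a=b$. For large $l$, its image under $(g^l,g^l)$ is periodic, and its two coordinates still have equal degrees. By (Q2),
$$g^l(y^{[k]})=L_k\bigl(g^l(y^{[1]})\bigr),$$
where $L_k$ belongs to a fixed finite group of linear polynomials. Pass to a subfamily on which $L_k$ is constant. Its second coordinates are siblings, and Proposition 4.2(b) shows that $V$ is special. ∎

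## 9. Proofs of Theorem 1 and the Corollary

Enlarge $K$ so that $V$ is defined over it, and take a generic sequence $z$ in $\Sigma$. A *circuit* is a minimal algebraically dependent set of nonconstant coordinates on $V$. The projection of $V$ to a circuit is dense in a hypersurface involving every variable. If all circuits are pairs giving special curves, then $V$ is special, by comparing dimensions.

**Proof of (A).** Call a coordinate *deep* if $[K(z_i):K]\to\infty$. Call it *shallow* if it is nonconstant and of bounded degree.

By Theorem 3, every circuit containing a deep coordinate is a pair giving a special curve. Its other coordinate is then deep too. So no circuit contains both deep and shallow coordinates. Comparing dimensions gives $V=V_1\times V_2$, where $V_1$ carries the constant and deep coordinates and is special, and $V_2$ carries the shallow ones.

Let $z_i$ be shallow. By Northcott's theorem, $\hat h(z_i)\to\infty$. So $z_i\in\mathcal G_{f_i}(\alpha_i)$, and $\alpha_i$ is not preperiodic. Write $f_i^k(z_i)=f_i^m(\alpha_i)$ with $k$ minimal. Comparing heights gives $m\geq k$. Thus $z_i$ and $f_i^{m-k}(\alpha_i)$ are siblings of level $k$. By Lemma 6.1, $k$ is bounded. This proves (A). ∎

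**Proof of (B).** In case (3) there are no shallow coordinates.

In the other cases, consider a circuit of shallow coordinates. After applying a fixed iterate of $F$, we may assume that $z_i=f_i^{k_i}(\alpha_i)$ on the circuit, with $k_i\to\infty$. By Proposition 4.3, it suffices to show that the circuit is a pair. In case (2) this is automatic.

In case (1), label the circuit so that $k_1\ge k_2\ge\cdots$. Its equation gives $h(z_1)\ll\max_{i\ge2}h(z_i)$. So $k_1-k_2$ is bounded, and hence constant along the ultrafilter. Then $z_1=f^{k_1-k_2}(z_2)$, and the circuit is a pair.

In case (4), use the original integer coordinates. Let $G_i$ be the complex Green function of $f_i$, and let $d$ be the common degree. A non-preperiodic integer escapes to infinity, so
$$\log|z_i|=d^{k_i}G_i(\alpha_i)+O(1),\qquad G_i(\alpha_i)>0.$$
The two largest monomials in the equation of the circuit have comparable sizes. Hence
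$$\sum_i e_id^{k_i}G_i(\alpha_i)=O(1)$$
for a fixed nonzero integer vector $(e_i)$.

Let $k=\max\{k_i:e_i\ne0\}$. Let $I'$ be the set of $i$ with $e_i\ne0$ for which $c_i=k-k_i$ is bounded, hence constant. For a large constant $c$, put $a_i=f_i^{c-c_i}(\alpha_i)$. Dividing by $d^{k-c}$ and taking the limit gives
$$\sum_{i\in I'}e_iG_i(a_i)=0.$$
Each $\Phi_i(a_i)^{d-1}$ is real, so $\prod_{i\in I'}\Phi_i(a_i)^{e_i}$ is a root of unity. By (Q6), some pair $(a_i,a_j)$ has an orbit that is not Zariski dense. This orbit contains $(z_i,z_j)$, so the circuit is $\{i,j\}$. ∎

**Proof of the Corollary.** Put $\mathcal G=\mathcal G_f(\alpha)$ and $q=\delta^2+1$. Let $Y\subset(\mathbb A^2)^{q+1}$ be the closed set of tuples lying on a common curve of degree at most $\delta$. By Theorem 1(B)(1), the set $Y\cap\mathcal G^{2q+2}$ is covered by finitely many special subvarieties $Y_k\subset Y$.

Let $W$ be an irreducible curve of degree $\delta$ containing distinct points $p_1,\dots,p_q\in\mathcal G^2$. By Bézout's theorem, the fibre of $Y$ over $(p_1,\dots,p_q)$ is $W$. So $W\cap\mathcal G^2$ is covered by the corresponding fibres of the $Y_k$, all of which lie in $W$.

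The finite fibres of the $Y_k$ have uniformly bounded cardinality. An infinite fibre must equal $W$. Since $Y_k$ is a product of points and curves, $W$ is then horizontal, vertical, or a factor of $Y_k$. In the last case it is special. ∎
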